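\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,mathrsfs,enumerate}
\usepackage[margin=2.5cm,centering]{geometry}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\scrS}{\mathscr{S}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bPsi}{\mathbf{\Psi}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ud}{\,\mathrm{d}}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
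\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title[A local strong Szeg\H{o} theorem]
{A local strong Szeg\H{o} theorem for orthogonal polynomials with bounded or
unbounded recurrence coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For an arbitrary self-adjoint Jacobi matrix, an open interval $I$ and $s\geq 1/2$,
we give a necessary and sufficient condition on the recurrence coefficients for the
orthogonality measure to be absolutely continuous on $I$ with the logarithm of its
density locally in the Sobolev space $H^s$. No reference operator is involved, and
nothing is assumed about the measure outside $I$. For $s>1/2$ we also obtain a
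Tur\'an type formula for the density and uniform asymptotics of the polynomials.
As an application we show that, for power decaying perturbations of the free Jacobi
matrix, slow oscillation of the coefficients is both necessary and sufficient for the
density to be smooth and positive.
\end{abstract}

\maketitle

\section{Introduction}
Given positive numbers $(a_n:n\geq0)$ and real numbers $(b_n:n\geq0)$, consider the
recurrence
\begin{equation}\label{eq:rec}
 a_nu_{n+1}+b_nu_n+a_{n-1}u_{n-1}=xu_n,\qquad n\geq1 .
\end{equation}
Its non-zero real solutions are the generalized eigenvectors associated with $x\in\RR$.
The solution with the initial values $1$ and $(x-b_0)/a_0$ is denoted by $(p_n(x))$.
The symmetric tridiagonal matrix with the diagonal $(b_n)$ and the off-diagonal $(a_n)$
acts on finitely supported sequences, and its closure $A$ in $\ell^2$ is the
\emph{Jacobi matrix}. Our only standing assumption is that $A$ is self-adjoint. Then
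there is exactly one probability measure $\mu$ for which the polynomials $p_n$ are
orthonormal, and they form a basis of $L^2(\mu)$ (see \cite[Chapter 6]{Schmudgen}).
For a bounded function $f$, the entries of the matrix $f(A)$ are
\[
 [f]_{j,k}=\int_\RR f\,p_jp_k\ud\mu .
\]

A basic problem is to decide from the coefficients whether $\mu$ has a regular positive
density on a given interval, and to describe the polynomials there. Many sufficient
conditions are known. Coefficients of bounded variation were treated in \cite{MN,MNT},
the periodic version in \cite{GVA}, and unbounded coefficients in \cite{AG}; see also
\cite{Yafaev}. Stolz \cite{Stolz} and Moszy\'nski \cite{Moszynski} proved absolute
continuity for slowly oscillating coefficients. \'Swiderski and Trojan \cite{ST} showed,
in the bounded and in the unbounded case, that slow oscillation leads to a continuous
positive density, to a formula for it in terms of Tur\'an determinants, and to uniform
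asymptotics of $p_n$. In all these results the transfer matrices over a fixed period are
required to vary slowly, and the implication goes in one direction.

The known equivalences are of a different kind. The model is the strong Szeg\H{o} theorem
in the form due to Golinskii and Ibragimov \cite{GI}: the Verblunsky coefficients of a
measure on the circle are square summable with the weight $n$ if and only if the measure
is absolutely continuous and the logarithm of its density belongs to $H^{1/2}$. Ryckman
\cite{Ryckman1,Ryckman2} found its counterpart for perturbations of the free Jacobi
matrix. Square summable perturbations of free, periodic and finite gap matrices were
characterized in \cite{KS,DKS,Yuditskii}. These theorems refer to a fixed background and
constrain the whole measure, including its behavior at the edges and its point masses.
Remling's theorem \cite{Remling} is free from these restrictions. It says that the right
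limits of a bounded Jacobi matrix are reflectionless on the set where $\mu'>0$. However,
this condition is only necessary.

In this article we prove an equivalence which is local in the spectral parameter and holds
for every self-adjoint $A$. For a real function $\phi\in C_c^\infty(\RR)$ let
\[
 \tilde\phi(t)=\mathrm{p.v.}\int_\RR\frac{\phi(x)}{t-x}\ud x ,
\]
and define the \emph{Freud defects}
\[
 \alpha_n(\phi)=a_{n-1}[\tilde\phi]_{n-1,n}-\frac12\int_\RR\phi(x)\ud x,
 \qquad
 \beta_n(\phi)=[\tilde\phi]_{n,n}.
\]
We begin with the bounded case, where the statement is the simplest.

\begin{maintheorem}\label{thm:A}
Let $A$ be bounded, let $I$ be an open interval, and let $s\geq1/2$. The following
conditions are equivalent.
\begin{enumerate}[\rm (i)]
\item The measure $\mu$ is absolutely continuous on $I$ and $\log\mu'\in H^s_\loc(I)$.
\item For every $\phi\in C_c^\infty(I)$,
\[
 \sum_{n\geq1}n^{2s}\big(\alpha_n(\phi)^2+\beta_n(\phi)^2\big)<\infty .
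\]
\end{enumerate}
In particular, $\mu$ is given on $I$ by a positive $C^\infty$ density if and only if these
defects decay faster than any power of $n$.
\end{maintheorem}

The name of the defects comes from Freud's equations $[V']_{n,n}=0$ and
$a_{n-1}[V']_{n-1,n}=n$ for a weight $e^{-V}$, see \cite{Freud,Magnus}. For bounded $A$
they are local functions of the coefficients: by \eqref{eq:speed} and Duhamel's formula,
the influence of $a_k$ and $b_k$ on the $n$th defect decays faster than any power of
$|k-n|$. For a two-sided Jacobi matrix, all the defects with $\phi\in C_c^\infty(I)$ vanish
exactly when the matrix is reflectionless on $I$. Thus Remling's theorem says that the
defects tend to zero if $\mu'>0$ almost everywhere on $I$, and Theorem \ref{thm:A} shows
that this becomes a characterization once a rate is specified. The case $s=1/2$ is a local
version of the Golinskii--Ibragimov theorem. For $s<1/2$ the equivalence is false, see
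Remark \ref{rem:sharp}.

For unbounded coefficients both the size of the defects and the length of a step have to be
measured in terms of $A$. For $n\geq1$ we set
\[
 Y_n=\begin{pmatrix}p_n\\ a_{n-1}p_{n-1}\end{pmatrix},\qquad
 W_n=\int_\RR\frac{Y_n(t)Y_n(t)^t}{1+t^2}\ud\mu(t),\qquad
 D_n(\phi)=\begin{pmatrix}\beta_n(\phi)&\alpha_n(\phi)\\
 \alpha_n(\phi)&a_{n-1}^2\beta_{n-1}(\phi)\end{pmatrix}.
\]
The matrix $W_n$ is a rescaled $2\times2$ block of $(A^2+\Id)^{-1}$, and it is positive
definite. Let
\begin{equation}\label{eq:weights}
 \eps_n(\phi)=\big\|W_n^{-1/2}D_n(\phi)W_n^{-1/2}\big\|,\qquad
 \omega_n=\int_\RR\frac{p_n^2(t)}{1+t^2}\ud\mu(t),\qquad
 \tau_n=\sum_{k=0}^{n-1}\omega_k .
\end{equation}
For example, $\omega_n\asymp1$ if $A$ is bounded, and $\omega_n\asymp n^{-1/2}$ for the
Hermite polynomials. The next theorem is our main result.

\begin{maintheorem}\label{thm:B}
Let $A$ be self-adjoint, let $I$ be an open interval, and let $s\geq1/2$. The following
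conditions are equivalent.
\begin{enumerate}[\rm (i)]
\item The measure $\mu$ is absolutely continuous on $I$ and $\log\mu'\in H^s_\loc(I)$.
\item For every $\phi\in C_c^\infty(I)$,
\[
 \lim_{n\to\infty}\eps_n(\phi)=0\qquad\text{and}\qquad
 \sum_{n\geq1}\omega_n\tau_n^{2s}\eps_n(\phi)^2<\infty .
\]
\end{enumerate}
\end{maintheorem}

Theorems \ref{thm:A} and \ref{thm:B} are proven at the end of Section \ref{sec:converse}.
The proof passes through a third equivalent condition: the transfer matrices can be
diagonalized, smoothly in $x$, up to an error of the corresponding size (Corollary
\ref{cor:three}). Approximate diagonalization is the method of \cite{Stolz,ST}. It
therefore succeeds whenever (i) holds.

The diagonalization comes from a quadratic form which replaces the Tur\'an determinant. Let
\[
 E=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad
 \sigma=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
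\]
For $\chi\in C_c^\infty(\RR)$ and $h=\tilde\chi$ we define
\begin{equation}\label{eq:Q}
 Q_n(x)=\frac1\pi\int_\RR\frac{h(t)-h(x)}{t-x}\,Y_n(t)Y_n(t)^t\ud\mu(t)
 +\frac{h(x)}{2\pi}\,\sigma .
\end{equation}
Integrals of this shape are familiar from the ladder relations for exponential weights
\cite{Bauldry,BC,CI}, where $h=V'$. Here $h$ depends on the interval only, and not on the
measure.

\begin{maintheorem}\label{thm:C}
Let $A$ be self-adjoint and let $I$ be an open interval. Suppose that
\begin{equation}\label{eq:l1}
 \lim_{n\to\infty}\eps_n(\phi)=0\quad\text{and}\quad
 \sum_{n\geq1}\omega_n\eps_n(\phi)<\infty\qquad\text{for all }\phi\in C_c^\infty(I).
\end{equation}
This holds, in particular, if the conditions of Theorem \ref{thm:B} are satisfied for some
$s>1/2$. Then $\mu$ is absolutely continuous on $I$ with a continuous positive density.
Moreover, let $K\subset I$ be a compact interval and let $\chi\in C_c^\infty(I)$ be equal to
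$1$ on $K$. Then the following statements hold uniformly with respect to $x\in K$.
\begin{enumerate}[\rm (a)]
\item For every generalized eigenvector associated with $x$, the vectors
$U_n=(u_n,a_{n-1}u_{n-1})^t$ satisfy $\langle W_n^{-1}U_n,U_n\rangle\asymp u_0^2+u_1^2$.
\item We have
\[
 \lim_{n\to\infty}\big\langle Q_n(x)EY_n(x),EY_n(x)\big\rangle=\frac1{2\pi\mu'(x)} .
\]
\item For large $n$ the entry $\varkappa_n(x)=[Q_n(x)]_{1,1}$ is comparable to $\omega_n$, and
\[
 p_n(x)=\sqrt{\frac{2\varkappa_n(x)}{\pi\mu'(x)}}\,
 \Big(\sin\big(\Theta_n(x)+\eta(x)\big)+o(1)\Big),
\]
where $\eta$ is continuous and $\Theta_n$ are smooth real functions with
$\Theta_n'=(1+o(1))\sum_{k=1}^{n-1}\varkappa_k$.
\end{enumerate}
\end{maintheorem}

These statements are modeled on the three main theorems of \cite{ST}, but neither a period
nor a limit of the transfer matrices is needed. We do not claim that \eqref{eq:l1} covers
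every case treated there.

For power decaying perturbations of the free matrix, our criterion reduces to a linear one.
Let us call a bounded sequence $(x_n:n\geq0)$ \emph{slow} if the distribution
$\sum_nx_ne^{-in\xi}$ is a $C^\infty$ function on $(0,2\pi)$. Informally, $0$ is its only
frequency. The last theorem is a converse, in the smooth category, to the results on slowly
oscillating coefficients.

\begin{maintheorem}\label{thm:D}
Suppose that $|a_n-1|+|b_n|=O(n^{-\delta})$ for some $\delta>0$. Then $\mu$ is given on
$(-2,2)$ by a positive $C^\infty$ density if and only if the sequences $(a_n-1)$ and $(b_n)$
are slow.
\end{maintheorem}

Local conditions on the Fourier transform of the perturbation were used earlier in
\cite{Killip,Safronov}, under stronger decay assumptions, to prove the presence of absolutely
continuous spectrum. As an example, take $\delta\in(0,1)$ and
\[
 a_n\equiv1,\qquad b_n=n^{-\delta}\cos\Big(\frac n{\log n}\Big)\quad\text{for }n\geq2 .
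\]
No difference of $(b_n)$, of any order, is summable, so this sequence is in no Stolz class.
Repeated summation by parts shows that it is slow. Hence the density is smooth and positive
on $(-2,2)$, and Theorem \ref{thm:C} applies.

The article is organized as follows. In Section \ref{sec:green} we interpret the defects as
boundary values of Green matrices and normalize the recurrence. Section \ref{sec:osc}
contains two estimates for oscillatory integrals. In Section \ref{sec:diag} we show that a
smooth diagonalization forces regularity of $\mu$, see Theorem \ref{thm:direct}. In Section
\ref{sec:turan} we construct such a diagonalization from $Q_n$, see Theorem \ref{thm:turan},
and we prove Theorem \ref{thm:C}. The converse implication is Theorem \ref{thm:converse} in
Section \ref{sec:converse}. Applications, including Theorem \ref{thm:D}, are given in
Section \ref{sec:appl}.

\subsection{Notation}
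The letter $c$ stands for positive constants which may differ between occurrences, and
$f\asymp g$ means $c^{-1}g\leq f\leq cg$. Intervals have non-empty interior. For smooth
functions on a compact interval $K$ we write $f_n=O_K(t_n)$ if
$\|f_n\|_{C^l(K)}\leq c_lt_n$ for \emph{every} $l\geq0$. Real and imaginary parts of matrices
are taken entrywise, $C^{-t}=(C^{-1})^t$, and $e_1,e_2$ is the standard basis of $\RR^2$. We
often use that $CE=EC^{-t}$ if $\det C=1$. A Herglotz function is a holomorphic function on
the upper half-plane $\CC_+$ with non-negative imaginary part. We set
$\hat f(\xi)=\int f(x)e^{-ix\xi}\ud x$, and $\Pi_\pm$ are the orthogonal projections of
$L^2(\RR)$ onto the spaces $L^2_\pm$ of functions with $\supp\hat f\subset\pm[0,\infty)$.

\section{Green matrices}\label{sec:green}
In this section we collect the identities used later and choose coordinates in which the
$n$th transfer matrix is $\Id+O(\omega_n)$. For $z=x+iy\in\CC_+$ let
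\[
 \psi_n(z)=\int_\RR\frac{p_n(t)}{t-z}\ud\mu(t),\qquad
 \Psi_n=\begin{pmatrix}\psi_n\\a_{n-1}\psi_{n-1}\end{pmatrix},\qquad
 \calK_n=\sum_{k<n}|p_k|^2,\qquad \calL_n=\sum_{k\geq n}|\psi_k|^2 .
\]
Then $0<\calL_n(z)\to0$, and $\calK_n(z)\to\infty$ because $A$ is self-adjoint. We use the
unimodular transfer matrices
\begin{equation}\label{eq:B}
 B_n(z)=\frac1{a_n}\begin{pmatrix}z-b_n&-1\\a_n^2&0\end{pmatrix}
 =B_n(0)\big(\Id-zEe_1e_1^t\big).
\end{equation}
For $n\geq1$ we have $Y_{n+1}=B_nY_n$ and $\Psi_{n+1}=B_n\Psi_n$. For $U\in\CC^2$ put
$\{U\}=\Im(U_1\overline{U_2})$, which is invariant under $\SL(2,\RR)$. The usual Wronskian
identities read
\begin{equation}\label{eq:wr}
 \det(\Psi_n,Y_n)=1,\qquad\{Y_n\}=y\calK_n,\qquad\{\Psi_n\}=-y\calL_n .
\end{equation}
By orthogonality, for every polynomial $q$ of degree at most $k$,
\begin{equation}\label{eq:orth}
 \int_\RR\frac{q(t)p_k(t)}{t-z}\ud\mu(t)=q(z)\psi_k(z).
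\end{equation}
Consequently, the \emph{Green matrix} satisfies
\begin{equation}\label{eq:M}
 M_n(z):=\int_\RR\frac{Y_n(t)Y_n(t)^t}{t-z}\ud\mu(t)-\frac\sigma2
 =\frac12\big(Y_n\Psi_n^t+\Psi_nY_n^t\big)(z).
\end{equation}
It is a symmetric matrix Herglotz function with $\Im M_n(i)=W_n$, and
\begin{equation}\label{eq:cov}
 \det M_n=-\tfrac14,\qquad M_{n+1}=B_nM_nB_n^t .
\end{equation}
The defects are the real parts of its boundary values: for $\phi\in C_c^\infty(\RR)$,
\begin{equation}\label{eq:bv}
 \lim_{y\to0^+}\int_\RR\phi(x)M_n(x+iy)\ud x=D_n(\phi)+i\pi\int_\RR\phi\,Y_nY_n^t\ud\mu .
\end{equation}
Finally, \eqref{eq:orth} and Parseval's identity give
\begin{equation}\label{eq:pars}
 \int_\RR\frac{Y_n(t)Y_n(t)^t}{|t-z|^2}\ud\mu(t)
 =\big(\calK_n\Psi_n\Psi_n^*+\calL_nY_nY_n^*\big)(z).
\end{equation}

Let $d_n=\sqrt{\det W_n}$. Given rotations $O_n$, we set
$C_n=d_n^{1/2}O_nW_n^{-1/2}\in\SL(2,\RR)$ and
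\begin{gather*}
 \bY_n=C_nY_n,\qquad\bPsi_n=C_n\Psi_n,\qquad\bB_n=C_{n+1}B_nC_n^{-1},\qquad v_n=C_n^{-t}e_1,\\
 \bM_n=C_nM_nC_n^t,\qquad\bD_n=C_nD_nC_n^t,\qquad\bQ_n=C_nQ_nC_n^t .
\end{gather*}
Then $\Im\bM_n(i)=d_n\Id$, $\|\bD_n(\phi)\|=d_n\eps_n(\phi)$ and $|v_n|^2=\omega_n/d_n$.

\begin{proposition}\label{prop:gauge}
Suppose that
\begin{equation}\label{eq:H}
 \lim_{n\to\infty}\eps_n(\phi)=0\qquad\text{for all }\phi\in C_c^\infty(I).
\end{equation}
Then the rotations $O_n$ can be chosen so that the following holds.
\begin{enumerate}[\rm (a)]
\item $d_n\asymp1$ and $\|\bM_n(i)\|\leq c$.
\item $\bB_n(z)-\Id$ is a polynomial of degree one whose coefficients are $O(\omega_n)$.
\item Both coordinates of $\bPsi_n(i)$ have modulus comparable to $|\bPsi_n(i)|$, and
\[
 \log\frac{|\bPsi_k(i)|}{|\bPsi_n(i)|}\asymp\tau_n-\tau_k,\qquad n>k .
\]
Moreover, $\tau_n\to\infty$.
\end{enumerate}
\end{proposition}
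\begin{proof}
Let $N_n=W_n^{-1/2}M_n(i)W_n^{-1/2}$, so that $\Im N_n=\Id$. Take $\phi\in C_c^\infty(I)$ with
$\int\phi=1$. Then
\[
 D_n(\phi)=\Re M_n(i)+\int_\RR\Big(\tilde\phi(t)-\frac t{1+t^2}\Big)Y_nY_n^t\ud\mu ,
\]
and the function in the parentheses is $O((1+t^2)^{-1})$. Hence $(N_n)$ is bounded. Since
$1\leq|\det N_n|=1/(4d_n^2)$, we obtain (a).

By \eqref{eq:B}, $\bB_n(z)=\bB_n(0)(\Id-zEv_nv_n^t)$, and $|v_n|^2\asymp\omega_n\leq1$. Taking
imaginary parts in \eqref{eq:cov} at $z=i$, we get
\[
 d_{n+1}\bB_n(0)^{-1}\bB_n(0)^{-t}=d_n\Id+O(\omega_n).
\]
So the two eigenvalues of $\bB_n(0)^{-1}\bB_n(0)^{-t}$ differ by $O(\omega_n)$. Their product
is $1$, thus both are $1+O(\omega_n)$. Choosing $O_{n+1}$ inductively so that $\bB_n(0)$ is
positive definite, we obtain (b).

In the rest of the proof $z=i$. By \eqref{eq:pars}, the matrix with the columns
$(\calK_n/d_n)^{1/2}\bPsi_n$ and $(\calL_n/d_n)^{1/2}\bY_n$ is unitary. In view of
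\eqref{eq:wr}, this gives $\calK_n\calL_n=d_n^2$ and $|\bPsi_n|^2=d_n/\calK_n=\calL_n/d_n$. The
product of the moduli of the coordinates of $\bPsi_n$ is at least
$|\{\bPsi_n\}|=d_n|\bPsi_n|^2$, which proves the first assertion of (c). The upper left entry
of \eqref{eq:pars} is
\[
 \frac{\omega_n}{d_n^2}=\frac{|\psi_n|^2}{\calL_n}+\frac{|p_n|^2}{\calK_n}.
\]
The left-hand side is bounded and $|\bPsi_n|^{-4}=\calK_n/\calL_n$, so
\[
 4\log\frac{|\bPsi_n|}{|\bPsi_{n+1}|}
 =\log\Big(1+\frac{|p_n|^2}{\calK_n}\Big)-\log\Big(1-\frac{|\psi_n|^2}{\calL_n}\Big)
 \geq c^{-1}\omega_n .
\]
The opposite estimate follows from (b). Since $|\bPsi_n|^2=\calL_n/d_n\to0$, we conclude that
$\tau_n\to\infty$.
\end{proof}

\section{Oscillatory integrals}\label{sec:osc}
In this section and the next one, $(\omega_n)$ may be any sequence in $(0,1]$ such that
$\tau_n=\sum_{k<n}\omega_k\to\infty$. We call it a \emph{weight}, and we set
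\[
 \Delta_j=\{n:2^j\leq\tau_n<2^{j+1}\},\qquad\text{so that}\qquad
 \sum_{n\in\Delta_j}\omega_n\leq2^j+1 .
\]

\begin{definition}
A sequence $(\theta_n:n\geq n_0)$ of smooth real functions on a compact interval $K$ is a
\emph{regular phase} if for all $n>k\geq n_0$ and $l\geq1$ we have on $K$
\[
 \theta_n'-\theta_k'\geq c^{-1}(\tau_n-\tau_k)-c,\qquad
 \big|\theta_n^{(l)}-\theta_k^{(l)}\big|\leq c_l(1+\tau_n-\tau_k).
\]
\end{definition}

In the two lemmas below, $(\theta_n)$ is a regular phase on $K$, $g_n$ are smooth complex
functions on $\RR$ supported in $K$ with $g_n=O_K(1)$, and $\varphi_n=g_ne^{2i\theta_n}$.

\begin{lemma}\label{lem:bessel}
For all finitely supported sequences $(x_n)$ and all $f\in L^2(\RR)$,
\[
 \Big\|\sum_n\omega_nx_n\varphi_n\Big\|_{L^2}^2\leq c\sum_n\omega_n|x_n|^2,\qquad
 \sum_n\omega_n\Big|\int_\RR f\varphi_n\ud x\Big|^2\leq c\|f\|_{L^2}^2 .
\]
\end{lemma}
\begin{proof}
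Integrating by parts twice when $|\tau_n-\tau_k|$ is large, we get
$|\int\varphi_n\overline{\varphi_k}|\leq c(1+|\tau_n-\tau_k|)^{-2}$. Since
$\sum_k\omega_k(1+|\tau_n-\tau_k|)^{-2}\leq c$, the first inequality follows from Schur's
test. The second one is its dual.
\end{proof}

\begin{lemma}\label{lem:sob}
If $f\in H^s(\RR)$ and $s\geq1/2$, then
\[
 \sum_n\omega_n\tau_n^{2s}\Big(\Big|\int_\RR f\varphi_n\ud x\Big|^2
 +\|\Pi_-(f\varphi_n)\|_{L^2}^4\Big)<\infty,
 \qquad\lim_{n\to\infty}\|\Pi_-(f\varphi_n)\|_{H^{1/2}}=0 .
\]
\end{lemma}
\begin{proof}
There is $\kappa\in(0,1)$ such that for large $j$ and $n\in\Delta_j$ we have
$\theta_n'\geq\kappa2^j$ and $|\theta_n^{(l)}|\leq c_l2^j$ for $l\geq1$. Repeated integration by
parts gives, for every $N$,
\[
 |\widehat{\varphi_n}(\xi)|\leq c_N(2^j+|\xi|)^{-N},\qquad\xi\leq\kappa2^j .
\]
Let $f_j$ be the part of $f$ with frequencies $|\xi|>\kappa2^{j-1}$. Then the Fourier transform
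of $(f-f_j)\varphi_n$ is $O((2^j+|\xi|)^{-N})$ for $\xi\leq0$ and every $N$. Hence, for
$n\in\Delta_j$, we may replace $f$ by $f_j$ in all three expressions. Observe that the numbers
$t_j=4^{js}\|f_j\|_{L^2}^2$ are summable. By Lemma \ref{lem:bessel} and the boundedness of
$\varphi_n$, the block $\Delta_j$ contributes to the series at most
\[
 c\,t_j+c\,2^j4^{js}\|f_j\|_{L^2}^4=c\,t_j+c\,2^{j(1-2s)}t_j^2 ,
\]
which is summable because $s\geq1/2$. Finally, by interpolation between $L^2$ and $H^1$,
\[
 \|f_j\varphi_n\|_{H^{1/2}}\leq c\big(\|f_j\|_{H^{1/2}}+2^{j/2}\|f_j\|_{L^2}\big)
 \leq c\|f_j\|_{H^{1/2}},
\]
and the right-hand side tends to zero.
\end{proof}

\section{Smooth diagonalization}\label{sec:diag}
Here we show that $\mu$ is regular if the transfer matrices are approximately conjugate to
rotations. The following notion is a smooth variant of the uniform diagonalization from
\cite{ST}. We do not require the conjugating matrices to converge.

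\begin{definition}\label{def:diag}
Let $K$ be a compact interval, let $(\omega_n)$ be a weight, and let $0\leq\gamma_n\to0$. A
sequence of smooth maps $G_n:K\to\SL(2,\RR)$, $n\geq n_0$, is a \emph{smooth diagonalization
with the error $(\gamma_n)$} if
\[
 G_n^{-1}G_n'=O_K(1),\qquad|G_n^te_1|^2\asymp\omega_n ,
\]
and the matrices $X_n=G_{n+1}^{-1}B_nG_n$ satisfy
\[
 X_n'=O_K(\omega_n),\qquad X_n^tX_n=\Id+O_K(\omega_n\gamma_n).
\]
\end{definition}

Since $(G_n^te_1)'=(G_n^{-1}G_n')^tG_n^te_1$, we then also have
\begin{equation}\label{eq:Ge}
 G_n^te_1=O_K(\omega_n^{1/2}).
\end{equation}
Let us fix a smooth diagonalization. We identify $\RR^2$ with $\CC$, so that $E$ is the
multiplication by $i$. The next lemma introduces Pr\"ufer type variables.

\begin{lemma}\label{lem:prufer}
There are a regular phase $(\theta_n)$ on $K$ and functions $r_n=O_K(\omega_n\gamma_n)$ with the
following property. If $x\in K$, $U_n\in\RR^2$ and $U_{n+1}=B_n(x)U_n$, then
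$V_n=e^{i\theta_n}G_n^{-1}U_n$ satisfies
\begin{equation}\label{eq:prufer}
 V_{n+1}=(\Id+R_n)V_n,\qquad
 R_n\zeta=\big(\sqrt{1+|r_n|^2}-1\big)\zeta+r_ne^{2i\theta_n}\bar\zeta .
\end{equation}
Moreover, $\theta_n'=\frac12\sum_{k=n_0}^{n-1}|G_k^te_1|^2+o(\tau_n)$ uniformly on $K$.
\end{lemma}
\begin{proof}
Write $X_n\zeta=\lambda_n\zeta+\nu_n\bar\zeta$. Then $|\lambda_n|^2-|\nu_n|^2=1$ and
\[
 X_n^tX_n\zeta=(|\lambda_n|^2+|\nu_n|^2)\zeta+2\overline{\lambda_n}\nu_n\bar\zeta .
\]
As $\lambda_n=O_K(1)$ and $|\lambda_n|\geq1$, we get $\nu_n=O_K(\omega_n\gamma_n)$. Let
$\lambda_n=|\lambda_n|e^{-i\vartheta_n}$ with smooth $\vartheta_n$. Then
$\vartheta_n'=O_K(\omega_n)$, and \eqref{eq:prufer} holds with $r_n=e^{i\vartheta_n}\nu_n$ and
$\theta_n=\sum_{k=n_0}^{n-1}\vartheta_k$. It remains to compute $\vartheta_n'$. By \eqref{eq:B},
\[
 X_n^{-1}X_n'=G_n^{-1}G_n'-E(G_n^te_1)(G_n^te_1)^t-X_n^{-1}G_{n+1}^{-1}G_{n+1}'X_n .
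\]
We apply the functional $\ell(X)=\frac12\tr(E^tX)$, which is invariant under conjugation by
rotations. Since $X_n=e^{-i\vartheta_n}(\Id+O_K(\omega_n\gamma_n))$, we obtain
\[
 \vartheta_n'=\tfrac12|G_n^te_1|^2+\ell(G_{n+1}^{-1}G_{n+1}')-\ell(G_n^{-1}G_n')
 +O(\omega_n\gamma_n).
\]
The two middle terms telescope to a bounded quantity, and $\gamma_n\to0$. Summation gives both
the lower bound for $\theta_n'-\theta_k'$ and the last assertion.
\end{proof}

The following is a version of Carmona's formula \cite{Carmona}, see also \cite{Simon}.

\begin{lemma}\label{lem:carmona}
For every continuous function $f$ supported in the interior of $K$,
\[
 \lim_{n\to\infty}\frac1\pi\int_K\frac{f(x)}{|G_n(x)^{-1}Y_n(x)|^2}\ud x=\int_Kf\ud\mu .
\]
\end{lemma}
\begin{proof}
We have $G_n(x_0)^{-1}G_n(x)=\Id+O(|x-x_0|)$ uniformly in $n$. By a partition of unity, it is
therefore enough to treat an arbitrary sequence of constant matrices $G_n\in\SL(2,\RR)$. Write
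$\Psi_n=Z_n+\psi_0Y_n$, where $Z_n$ is a vector of real polynomials with $\det(Z_n,Y_n)=1$. Let
$\ell_n(U)=(G_n^{-1}U)_1+i(G_n^{-1}U)_2$ for $U\in\CC^2$. Then $|\ell_n(U)|^2\geq4\{U\}$, so
$\ell_n(Y_n)$ has no zeros in $\CC_+$. It has none on $\RR$ either. The rational function
$m_n=-\ell_n(Z_n)/\ell_n(Y_n)$ vanishes at infinity and $\Im m_n=|G_n^{-1}Y_n|^{-2}$ on $\RR$.
Thus $m_n$ is the Stieltjes transform of $\pi^{-1}|G_n^{-1}Y_n|^{-2}\ud x$. For $z\in\CC_+$,
both $m_n(z)$ and $\psi_0(z)$ lie in the Weyl disc of all $\zeta$ with
$\{Z_n(z)+\zeta Y_n(z)\}\leq0$. Its diameter $1/(y\calK_n(z))$ tends to zero. Hence
$m_n\to\psi_0$ on $\CC_+$, which implies vague convergence of the measures.
\end{proof}

\begin{theorem}\label{thm:direct}
Suppose that there is a smooth diagonalization on $K$ with the error $(\gamma_n)$. Let
$V_n=e^{i\theta_n}G_n^{-1}Y_n$, and let $K^\circ$ be the interior of $K$.
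\begin{enumerate}[\rm (a)]
\item If $\sum\omega_n\gamma_n<\infty$, then the products $(\Id+R_n)\cdots(\Id+R_{n_0})$ converge
uniformly on $K$ to a continuous map with values in $\SL(2,\RR)$. In particular, $(V_n)$
converges uniformly to a continuous function $V$ without zeros, and
$\mathrm{d}\mu=\pi^{-1}|V|^{-2}\ud x$ on $K^\circ$.
\item If $s\geq1/2$ and $\sum\omega_n\tau_n^{2s}\gamma_n^2<\infty$, then $\mu$ is absolutely
continuous on $K^\circ$ and $\log\mu'\in H^s_\loc(K^\circ)$.
\end{enumerate}
\end{theorem}
\begin{proof}
We have $\det(\Id+R_n)=1$ and $\|R_n\|\leq c\omega_n\gamma_n$, so (a) follows from Lemma
\ref{lem:carmona}.

To prove (b), fix a compact interval $K_0\subset K^\circ$ and an integer $L>s$. For large $j$
write $\Delta_j=\{n_j,\dots,n_{j+1}-1\}$ and
\[
 t_j=\Big(\sum_{n\in\Delta_j}\omega_n\gamma_n^2\Big)^{1/2},\qquad
 \delta_j=\sum_{n\in\Delta_j}\omega_n\gamma_n .
\]
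Then $\sum4^{js}t_j^2<\infty$, and $\delta_j\leq c2^{j/2}t_j\to0$ because $s\geq1/2$. The norms
\[
 \|f\|_{p,j}=\sum_{l=0}^L\frac{2^{-jl}}{l!}\|f^{(l)}\|_{L^p(K_0)}
\]
satisfy $\|fg\|_{p,j}\leq\|f\|_{\infty,j}\|g\|_{p,j}$. For $n\in\Delta_j$ let
$T_n=(\Id+R_n)\cdots(\Id+R_{n_j})-\Id$.

\begin{claim}\label{cl:block}
For $n\in\Delta_j$ we have $\|T_n\|_{\infty,j}\leq c\delta_j$ and $\|T_n\|_{2,j}\leq ct_j$.
\end{claim}
Indeed, $\theta_k'=O_K(2^j)$ for $k\in\Delta_j$. So for $l\leq L$,
\[
 2^{-jl}\big(r_ke^{2i\theta_k}\big)^{(l)}=\omega_k\gamma_k\,g_{k,l}\,e^{2i\theta_k},
 \qquad g_{k,l}=O_K(1).
\]
Hence $\|R_k\|_{\infty,j}\leq c\omega_k\gamma_k$, which gives the first bound. Multiplying
$g_{k,l}$ by a cutoff equal to $1$ on $K_0$ and using Lemma \ref{lem:bessel}, we also get
$\|\sum_{k=n_j}^nR_k\|_{2,j}\leq c(t_j+t_j^2)\leq ct_j$. Since
\[
 T_n=\sum_{k=n_j}^nR_k+\sum_{k=n_j+1}^nR_kT_{k-1},
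\]
the second bound follows from Gronwall's inequality.

Now write $T_{n_{j+1}-1}\zeta=\xi_j\zeta+\eta_j\bar\zeta$. For large $j$ we have
$|\xi_j|+|\eta_j|\leq1/2$ on $K_0$, and we can choose smooth branches $\Lambda_j=\log V_{n_j}$ so
that
\[
 f_j:=\Lambda_{j+1}-\Lambda_j=\log\big(1+\xi_j+\eta_je^{-2i\Im\Lambda_j}\big).
\]
We show by induction on $l\in\{1,\dots,L\}$ that
$x_{j,l}=2^{-jl}\|\Lambda_j^{(l)}\|_{L^\infty(K_0)}$ is bounded in $j$. Suppose that this is known
for smaller orders. Each term which the chain rule produces for $f_j^{(l)}$ contains $\xi_j$,
$\eta_j$ or one of their derivatives as a factor, and $\Lambda_j^{(l)}$ appears in only one term,
linearly. Hence, pointwise on $K_0$,
\begin{equation}\label{eq:chain}
 2^{-jl}|f_j^{(l)}|\leq c(1+x_{j,l})\sum_{m=0}^l2^{-jm}\big(|\xi_j^{(m)}|+|\eta_j^{(m)}|\big).
\end{equation}
By Claim \ref{cl:block}, $x_{j+1,l}\leq2^{-l}(x_{j,l}+c\delta_j(1+x_{j,l}))$. Since
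$\delta_j\to0$, the induction step is complete. Using \eqref{eq:chain} and Claim \ref{cl:block}
once more, we get $\|f_j\|_{2,j}\leq ct_j$.

Let $\chi$ be a smooth function supported in $K_0$. Then $\|\chi f_j\|_{L^2}\leq ct_j$ and
$\|\chi f_j\|_{H^L}\leq c2^{jL}t_j$. So the $m$th Littlewood--Paley piece of $\chi f_j$ has $H^s$
norm at most
\[
 c\,2^{js}t_j\min\big\{2^{(m-j)s},2^{-(m-j)(L-s)}\big\},
\]
and by Young's inequality $\sum_j\chi f_j$ converges in $H^s(\RR)$. Therefore $\log|V_{n_j}|$
converges in $H^s_\loc(K^\circ)$ to some function $\Lambda$. As
$H^{1/2}(\RR)\subset\mathrm{BMO}$, the John--Nirenberg inequality shows that
$|V_{n_j}|^{-2}\to e^{-2\Lambda}$ in $L^1_\loc(K^\circ)$. By Lemma \ref{lem:carmona},
$\mathrm{d}\mu=\pi^{-1}e^{-2\Lambda}\ud x$ on $K^\circ$.
\end{proof}

\section{Generalized Tur\'an determinants}\label{sec:turan}
From now on $\omega_n$ is again given by \eqref{eq:weights}. We fix $\chi\in C_c^\infty(I)$ and
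$h=\tilde\chi$, and we let $Q_n$ be as in \eqref{eq:Q}. The next proposition shows that the
increments of the associated quadratic form are given exactly by the defects. With $h(t)=t$,
the same computation gives the classical identity from \cite{DN}.

\begin{proposition}\label{prop:turan}
Let $x\in\RR$, $U\in\RR^2$ and $U^+=B_n(x)U$. Then
\begin{multline*}
 \pi\langle Q_{n+1}(x)EU^+,EU^+\rangle-\pi\langle Q_n(x)EU,EU\rangle\\
 =-\langle e_1,U\rangle\Big(\langle D_n(\chi)e_1,EU\rangle
 +a_n^{-1}\langle D_{n+1}(\chi)e_2,EU^+\rangle\Big).
\end{multline*}
\end{proposition}
\begin{proof}
Write $U=(u_n,a_{n-1}u_{n-1})^t$ and $U^+=(u_{n+1},a_nu_n)^t$. For $k\in\{n,n+1\}$ let
$\Omega_k(t)=a_{k-1}(u_kp_{k-1}(t)-u_{k-1}p_k(t))$. Then
\[
 \pi\langle Q_n(x)EU,EU\rangle=\int_\RR\frac{h(t)-h(x)}{t-x}\,\Omega_n^2\ud\mu
 -h(x)a_{n-1}u_{n-1}u_n ,
\]
and similarly for $n+1$. Let $w=a_nu_{n+1}-a_{n-1}u_{n-1}$. By \eqref{eq:rec},
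\[
 \Omega_{n+1}-\Omega_n=(x-t)u_np_n,\qquad
 \Omega_{n+1}+\Omega_n=u_n(a_{n-1}p_{n-1}-a_np_{n+1})+wp_n .
\]
Hence the left-hand side of the asserted identity equals
\[
 -u_n\int_\RR\big(h(t)-h(x)\big)p_n(\Omega_{n+1}+\Omega_n)\ud\mu-h(x)u_nw
 =\big(\alpha_{n+1}(\chi)-\alpha_n(\chi)\big)u_n^2-\beta_n(\chi)u_nw .
\]
Expanding the right-hand side gives the same expression.
\end{proof}

\begin{theorem}\label{thm:turan}
Assume \eqref{eq:H}. Let $K\subset I$ be a compact interval such that $\chi=1$ on $K$. Then for
large $n$ the matrices $Q_n$ are positive definite on $K$, $Q_n\asymp W_n$, and
$\det Q_n\to1/4$ uniformly on $K$. Moreover, there is a smooth diagonalization $(G_n)$ on $K$
with the error
\[
 \gamma_n=\eps_n(\chi)+\eps_n(x\chi)+\eps_n(x^2\chi)
\]
such that $G_nG_n^t=Q_n/\sqrt{\det Q_n}$.
\end{theorem}
\begin{proof}
We work in the coordinates from Proposition \ref{prop:gauge}. By \eqref{eq:M},
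\[
 \pi\bQ_n(x)=\int_\RR\Big(\frac{h(t)-h(x)}{t-x}+\frac{th(x)}{1+t^2}\Big)\bY_n\bY_n^t\ud\mu
 -h(x)\Re\bM_n(i).
\]
For $x\in K$, the function in the parentheses and all its $x$-derivatives are
$O((1+t^2)^{-1})$. Therefore $\bQ_n=O_K(1)$.

\begin{claim}\label{cl:def}
Every accumulation point $\bQ$ of $(\bQ_n)$ in $C(K)$ is positive definite and
$\det\bQ=1/4$.
\end{claim}
Passing to a further subsequence, we may assume that $\bM_n$ converges locally uniformly on
$\CC_+$ to a matrix Herglotz function $\bM$, and $\det\bM=-1/4$. Since
$\|\bM_n(x+iy)\|\leq c/y$ on bounded sets, the boundary values converge as distributions. By
\eqref{eq:bv} and \eqref{eq:H}, the boundary distribution of $\Re\bM$ vanishes on $I$. By the
reflection principle, $\bM$ extends holomorphically across $I$. So $\Im\bM(x)$ is positive
definite with the determinant $1/4$ for $x\in I$. Next, for smooth $\phi$ supported in $K$,
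Tricomi's identity
$\tilde\chi\tilde\phi-\pi^2\chi\phi=(\chi\tilde\phi+\phi\tilde\chi)^\sim$ gives
\[
 \int_\RR\phi(x)\frac{h(t)-h(x)}{t-x}\ud x=\pi^2\chi(t)\phi(t)+(\chi\tilde\phi)^\sim(t).
\]
Since also $\int\phi h=-\int\chi\tilde\phi$, we obtain
\[
 \int_\RR\phi\,\bQ_n\ud x=\pi\int_\RR\phi\,\bY_n\bY_n^t\ud\mu+\frac1\pi\bD_n(\chi\tilde\phi).
\]
The last term tends to zero by \eqref{eq:H}. Hence $\bQ=\Im\bM$ on $K$ by \eqref{eq:bv}, and the
claim follows.

By Claim \ref{cl:def} and the Arzel\`a--Ascoli theorem, $\bQ_n\asymp\Id$ for large $n$ and
$\det\bQ_n\to1/4$ uniformly on $K$. This is the first part of the theorem.

With $\bU=C_nU$ and $v_n^+=a_n^{-1}C_{n+1}^{-t}e_2$, Proposition \ref{prop:turan} takes the form
\[
 \pi\big\langle(\bB_n^{-1}\bQ_{n+1}\bB_n^{-t}-\bQ_n)E\bU,E\bU\big\rangle
 =-\langle v_n,\bU\rangle\Big(\langle\bD_n(\chi)v_n,E\bU\rangle
 +\langle\bD_{n+1}(\chi)v_n^+,E\bB_n\bU\rangle\Big).
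\]
Here $|v_n|^2=\omega_n/d_n$ and $|v_n^+|^2=\omega_n/d_{n+1}$. Moreover, by \eqref{eq:cov},
\eqref{eq:bv} and Proposition \ref{prop:gauge}(b), we have $\|\bD_{n+1}(\chi)\|\leq c\gamma_n$.
Thus
\begin{equation}\label{eq:almost}
 \bB_n^{-1}\bQ_{n+1}\bB_n^{-t}=\bQ_n+O_K(\omega_n\gamma_n).
\end{equation}
In particular, $\det\bQ_{n+1}=\det\bQ_n+O_K(\omega_n\gamma_n)$ and
$\bQ_{n+1}=\bQ_n+O_K(\omega_n)$. Let
\[
 P_n=\big(\bQ_n/\sqrt{\det\bQ_n}\big)^{1/2},\qquad G_n=C_n^{-1}P_n .
\]
Then $P_n^{\pm1}=O_K(1)$ and $P_{n+1}=P_n+O_K(\omega_n)$. Therefore
$G_n^{-1}G_n'=P_n^{-1}P_n'=O_K(1)$, $|G_n^te_1|^2=|P_nv_n|^2\asymp\omega_n$, and
$X_n=P_{n+1}^{-1}\bB_nP_n=\Id+O_K(\omega_n)$. Finally, by \eqref{eq:almost},
\[
 (X_n^tX_n)^{-1}=P_n^{-1}\bB_n^{-1}P_{n+1}^2\bB_n^{-t}P_n^{-1}=\Id+O_K(\omega_n\gamma_n),
\]
which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
If $s>1/2$, then $\sum\omega_n\tau_n^{-2s}<\infty$. So condition (ii) of Theorem \ref{thm:B}
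implies \eqref{eq:l1} by the Cauchy--Schwarz inequality.

Assume \eqref{eq:l1}, and apply Theorem \ref{thm:direct}(a) to the diagonalization from Theorem
\ref{thm:turan}. Since $K$ is arbitrary, $\mu$ has a continuous positive density on $I$, and
$|V|^2=1/(\pi\mu')$ on $K$. Statement (a) holds because
$\langle W_n^{-1}U_n,U_n\rangle\asymp|G_n^{-1}U_n|^2\asymp|U_{n_0}|^2$ for $n\geq n_0$. Statement
(b) follows from
\[
 \langle Q_nEY_n,EY_n\rangle=\sqrt{\det Q_n}\,|G_n^{-1}Y_n|^2=\sqrt{\det Q_n}\,|V_n|^2 .
\]
Lastly, $|G_n^te_1|^2=\varkappa_n/\sqrt{\det Q_n}=(2+o(1))\varkappa_n$ and
\[
 p_n=\langle G_n^te_1,G_n^{-1}Y_n\rangle=|G_n^te_1|\,|V_n|\cos\big(\Theta_n-\arg V_n\big),
 \qquad\Theta_n=\theta_n+\arg(G_n^te_1).
\]
This gives (c) with $\eta=\pi/2-\arg V$. The formula for $\Theta_n'$ follows from Lemma
\ref{lem:prufer} and \eqref{eq:Ge}.
\end{proof}

\section{From the measure to the recurrence coefficients}\label{sec:converse}
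In this section we estimate the defects in terms of $\mu$. On the circle, the Verblunsky
coefficients are to the leading order the Fourier coefficients of the scattering function, and
the error is governed by Hankel operators (see \cite{GC}). We follow the same scheme. Since there
is no background operator, the exponentials have to be constructed from the Weyl solution itself.

We use standard facts about the Smirnov class $N^+$ of $\CC_+$, see \cite[Chapter II]{Garnett}.
It is an algebra closed under division by outer functions, and for $F\in N^+$ the function
$\log|F|$ is bounded from above by the Poisson integral $\mathcal P$ of its boundary values, with
equality for outer $F$. Non-zero Herglotz functions are outer. Let
\[
 \mathfrak L(F)=\int_\RR\frac{\log_+|F(t)|}{1+t^2}\ud t .
\]
If $F$ is a Herglotz function, then $F+i$ is outer and $|F+i|\geq\max\{1,|F|\}$. Thus
\begin{equation}\label{eq:herg}
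 \mathfrak L(F)\leq\pi\log(1+|F(i)|).
\end{equation}
If $F$ is the Stieltjes transform of a finite real measure $\nu$ plus a real constant, we can
write it as a difference of two Herglotz functions, the second of which is imaginary at $i$.
This gives
\begin{equation}\label{eq:signed}
 \mathfrak L(F)\leq c\log\Big(2+|F(i)|+\int_\RR\frac{\mathrm{d}|\nu|(t)}{1+t^2}\Big).
\end{equation}
We say that a sequence $(F_n)$ in $N^+$ is \emph{tame} on a compact interval $K$ if
$\mathfrak L(F_n)$ and $\|F_n\|_{L^2(K)}$ are bounded. For vector functions this is understood
coordinatewise.

\begin{lemma}\label{lem:tame}
Let $(F_n)$ be tame on $K$, and let $\chi$ be smooth and supported in the interior of $K$. Then
$\Pi_-(\chi F_n)$ is bounded in $H^l(\RR)$ for every $l$. If in addition $F_n\to0$ pointwise on
$\CC_+$, then $\chi F_n\to0$ weakly in $L^2$ and $\|\Pi_-(\chi F_n)\|_{L^2}\to0$.
\end{lemma}
\begin{proof}
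For $x\in\supp\chi$ and $0<y\leq1$ we have
$\log|F_n(z)|\leq\mathcal P[1_K\log_+|F_n|](z)+c$. By Jensen's inequality,
$|F_n(z)|^2\leq c+c\,\mathcal P[1_K|F_n|^2](z)$. Thus $F_n(\cdot+iy)$ is bounded in
$L^2(\supp\chi)$, uniformly in $n$ and $y\in(0,1]$. Given $N$, let $\chi^\flat(x+iy)$ be the
function $\sum_{l\leq N}\chi^{(l)}(x)(iy)^l/l!$ multiplied by a smooth cutoff in $y$ which equals
$1$ near $0$ and vanishes for $y\geq1$. Then $|\bar\partial\chi^\flat|\leq cy^N$, and by Stokes'
formula
\[
 \widehat{\chi F_n}(\xi)=2i\iint_{\CC_+}\bar\partial\chi^\flat(z)F_n(z)e^{-i\xi z}\ud x\ud y .
\]
As $|e^{-i\xi z}|=e^{\xi y}$, this is $O((1+|\xi|)^{-N-1})$ for $\xi\leq0$, uniformly in $n$,
which proves the first assertion. If $F_n\to0$ pointwise, the same formula shows that
$\widehat{\chi F_n}(\xi)\to0$ for every $\xi\in\RR$. This gives the weak convergence and, by
dominated convergence, the last assertion.
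\end{proof}

For $q\in L^2\cap L^\infty$ let $\Gamma_q:L^2_+\to L^2_-$ be the Hankel operator
$\Gamma_qF=\Pi_-(qF)$. On the Fourier side its kernel is a multiple of $\hat q(\xi-\xi')$,
$\xi<0<\xi'$, so its Hilbert--Schmidt norm satisfies
\begin{equation}\label{eq:hankel}
 \|\Gamma_q\|_{\mathrm{HS}}\leq c\|\Pi_-q\|_{H^{1/2}} .
\end{equation}
Recall also that $\int FG\ud x=0$ for $F,G\in L^2_+$.

\begin{theorem}\label{thm:converse}
Let $s\geq1/2$. Suppose that $\mu$ is absolutely continuous on $I$ and
$\log\mu'\in H^s_\loc(I)$. Then condition {\rm(ii)} of Theorem \ref{thm:B} holds.
\end{theorem}
\begin{proof}
Fix $\phi\in C_c^\infty(I)$. Choose compact intervals $K_0\subset K\subset K_1\subset I$, each in
the interior of the next, and real smooth functions $\chi,\chi_1$ supported in $K_0$ such that
$\chi=1$ on $\supp\phi$ and $\chi_1=1$ on $\supp\chi$. Let $g\in H^s(\RR)$ be real, compactly
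supported and equal to $\log(\pi\mu')$ on $K_1$. We define a local Szeg\H{o} function and a local
scattering function by
\[
 \calF(z)=\exp\Big(\frac1{2\pi i}\int_\RR\frac{g(t)}{t-z}\ud t\Big),\qquad
 \calR(x)=\calF(x)/\overline{\calF(x)}=e^{i\tilde g(x)/\pi}.
\]
The function $\calF$ is outer and $|\calF|^2=e^g$ on $\RR$. Since $\tilde g\in H^s(\RR)$ is real,
we have $\chi_1\calR\in H^s(\RR)$. Indeed, for $s>1/2$ the space $H^s$ is a Banach algebra, and
for $s=1/2$ it suffices that $t\mapsto e^{it}$ is Lipschitz. Furthermore, $g$ is the sum of a
bounded function and a function with arbitrarily small BMO norm. So $e^{\pm g}$ are Muckenhoupt
$A_2$ weights and belong to $L^p_\loc$ for every $p<\infty$.

In particular, $M_n(\cdot+iy)$ converges in $L^2(K)$ as $y\to0^+$. Almost everywhere on $K_1$,
\begin{equation}\label{eq:jump}
 \Psi_n-\overline{\Psi_n}=2i|\calF|^2Y_n .
\end{equation}
Inserting this into \eqref{eq:M}, we get $2\Re M_n=|\calF|^{-2}\Im(\Psi_n\Psi_n^t)$. Hence, by
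\eqref{eq:bv},
\begin{equation}\label{eq:defect}
 D_n(\phi)=\frac12\Im\int_\RR\phi\,\calR\,\frac{\Psi_n\Psi_n^t}{\calF^2}\ud x .
\end{equation}

\begin{claim}\label{cl:tame}
The sequence $F_n=W_n^{-1/2}\Psi_n/\calF$ is tame on $K$.
\end{claim}
The function $W_n^{-1/2}\Psi_n$ is the Stieltjes transform of $W_n^{-1/2}Y_n\ud\mu$, and
\[
 \int_\RR\frac{|W_n^{-1/2}Y_n|^2}{1+t^2}\ud\mu=2,\qquad\text{hence}\qquad
 \int_\RR\frac{|W_n^{-1/2}Y_n|}{\sqrt{1+t^2}}\ud\mu\leq\sqrt2 .
\]
So $\mathfrak L(F_n)$ is bounded by \eqref{eq:signed}. The part of the Stieltjes transform coming
from $\RR\setminus K_1$ is uniformly bounded on $K$. The functions $1_{K_1}\mu'W_n^{-1/2}Y_n$ are
bounded in $L^2(e^{-g}\ud x)$. By the Hunt--Muckenhoupt--Wheeden theorem \cite{HMW}, the Hilbert
transform is bounded on $L^2(w\ud x)$ for every $w\in A_2$, so the remaining part is bounded in
$L^2(e^{-g}\ud x)$. This proves the claim.

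\begin{claim}\label{cl:zero}
We have $\eps_n(\phi)\to0$.
\end{claim}
By \eqref{eq:pars}, $\calK_n(z)|W_n^{-1/2}\Psi_n(z)|^2$ is bounded for each $z\in\CC_+$. Thus
$F_n\to0$ pointwise. By \eqref{eq:defect} and Lemma \ref{lem:tame},
\[
 W_n^{-1/2}D_n(\phi)W_n^{-1/2}
 =\frac12\Im\int_\RR\big(\Gamma_{\phi\calR}\Pi_+(\chi F_n)\big)\big(\Pi_+(\chi F_n)\big)^t\ud x+o(1).
\]
The operator $\Gamma_{\phi\calR}$ is compact by \eqref{eq:hankel}, and $\chi F_n\to0$ weakly, so
the claim follows.

Since $\phi$ was arbitrary, \eqref{eq:H} holds, and we may use Proposition \ref{prop:gauge} from
now on.

\begin{claim}\label{cl:phase}
There are functions $\theta_n$, holomorphic on $\CC_+$ and across the interior of $K$, where they
are real, such that $(\theta_n)$ is a regular phase on $K_0$ and the sequences
\[
 \Phi_n=e^{-i\theta_n}\bPsi_n/\calF,\qquad\Xi_n=e^{i\theta_n}\calF\,\bY_n
\]
are tame on $K$.
\end{claim}
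Let $u_n$ and $y_n$ be the first coordinates of $\bPsi_n$ and $\bY_n$, respectively. By
\eqref{eq:wr}, the functions $\psi_0$ and $-\psi_k/\psi_{k-1}$ are Herglotz. The quotient
$u_n/\psi_{n-1}$ is a non-zero real affine function of $\psi_n/\psi_{n-1}$. Therefore $u_n$ is
outer. Let $\rho_n=\log|u_n/\calF|$ on $\RR$. We split the outer function as
$u_n/\calF=e^{i\theta_n}o_n$, where
\[
 o_n(z)=\exp\Big(\frac1{\pi i}\int_K\frac{\rho_n(t)}{t-z}\ud t\Big),\qquad
 \theta_n(z)=c_n-\frac1\pi\int_{\RR\setminus K}\Big(\frac1{t-z}-\frac t{1+t^2}\Big)\rho_n(t)\ud t ,
\]
and $c_n\in\RR$. We need three estimates for $\rho_n$.

First, \eqref{eq:jump} and \eqref{eq:wr} give $\{\bPsi_n/\calF\}=-1$ on $K$. So the product of the
moduli of the two coordinates of $\bPsi_n/\calF$ is at least $1$, and thus
$|\rho_n|\leq\log|\bPsi_n/\calF|$ on $K$. By Claim \ref{cl:tame},
\begin{equation}\label{eq:rho1}
 \int_K|\rho_n|\ud t\leq c .
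\end{equation}
Second, for $n>k$, Proposition \ref{prop:gauge}(c) shows that
\begin{equation}\label{eq:rho2}
 c^{-1}(\tau_n-\tau_k)-c\leq\log\Big|\frac{u_k(i)}{u_n(i)}\Big|
 =\frac1\pi\int_\RR\frac{\rho_k-\rho_n}{1+t^2}\ud t\leq c(\tau_n-\tau_k)+c .
\end{equation}
Third, $y_ku_k=[\bM_k]_{1,1}$ is a Herglotz function whose value at $i$ has modulus comparable
to $1$. By \eqref{eq:herg}, $\mathfrak L(-1/(y_ku_k))\leq c$. By \eqref{eq:orth}, for $n>k$ the
function $y_ku_n$ is the Stieltjes transform of $y_ky_n\ud\mu$. Its value at $i$ is bounded by
\eqref{eq:rho2}, and $\int|y_ky_n|(1+t^2)^{-1}\ud\mu\leq\sqrt{d_kd_n}$. So
$\mathfrak L(y_ku_n)\leq c$ by \eqref{eq:signed}. Consequently,
\begin{equation}\label{eq:rho3}
 \int_\RR\frac{(\rho_k-\rho_n)_-}{1+t^2}\ud t=\mathfrak L(u_n/u_k)\leq c,\qquad n>k .
\end{equation}
By \eqref{eq:rho1}--\eqref{eq:rho3}, the integral of $(\rho_k-\rho_n)_+/(1+t^2)$ over
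$\RR\setminus K$ also lies between $c^{-1}(\tau_n-\tau_k)-c$ and $c(\tau_n-\tau_k)+c$. Now
\[
 \theta_n^{(l)}(x)-\theta_k^{(l)}(x)
 =\frac{l!}\pi\int_{\RR\setminus K}\frac{\rho_k(t)-\rho_n(t)}{(t-x)^{l+1}}\ud t,\qquad l\geq1,
\]
and $(t-x)^2\asymp1+t^2$ for $x\in K_0$ and $t\notin K$. Hence $(\theta_n)$ is a regular phase on
$K_0$.

It remains to check tameness. On $K$ we have $|\Phi_n|=d_n^{1/2}|F_n|$ and
$|\Xi_n|^2=\pi\mu'|\bY_n|^2$, so both sequences are bounded in $L^2(K)$. Let $m_n$ be the second
coordinate of $\bPsi_n$ divided by $u_n$. By \eqref{eq:wr} it is a Herglotz function, and
$|m_n(i)|\leq c$ by Proposition \ref{prop:gauge}(c). By \eqref{eq:wr} and \eqref{eq:M},
\[
 \Phi_n=o_n\begin{pmatrix}1\\m_n\end{pmatrix},\qquad
 \Xi_n=\frac{u_n\bY_n}{o_n}
 =\frac1{o_n}\begin{pmatrix}[\bM_n]_{1,1}\\ [\bM_n]_{1,2}+\frac12\end{pmatrix}.
\]
Thus the coordinates belong to $N^+$, and $\mathfrak L$ is bounded on them by \eqref{eq:herg},
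\eqref{eq:signed} and \eqref{eq:rho1}. The claim is proven.

We can now estimate the defects. Let $q_n=\chi_1^2\calR e^{2i\theta_n}$ and $f_n=\chi\Phi_n$.
Multiplying \eqref{eq:jump} by $\chi e^{i\theta_n}C_n/\overline{\calF}$, we get
\[
 \overline{f_n}=q_nf_n-2i\chi\Xi_n .
\]
Since $\Pi_-\overline{f_n}=\overline{\Pi_+f_n}$, this yields the decomposition $f_n=S_n+Z_n$, where
\[
 S_n=\Pi_-(\chi\Phi_n)+2i\,\overline{\Pi_-(\chi\Xi_n)},\qquad
 Z_n=\overline{\Pi_-(q_nf_n)}\in L^2_+ .
\]
By Claim \ref{cl:phase} and Lemma \ref{lem:tame}, $(S_n)$ is bounded in every $H^l(\RR)$, so
$S_n=O_{K_0}(1)$. By \eqref{eq:hankel} and Lemma \ref{lem:sob} with $f=\chi_1\calR$ and
$g_n=\chi_1$, we have $\|\Gamma_{q_n}\|\to0$. As
$\overline{Z_n}=\Pi_-(q_nS_n)+\Gamma_{q_n}Z_n$, for large $n$ we obtain
\[
 \|Z_n\|_{L^2}\leq2\|\Pi_-(q_nS_n)\|_{L^2} .
\]
By \eqref{eq:defect}, $2\bD_n(\phi)=\Im\int\phi q_n(S_n+Z_n)(S_n+Z_n)^t\ud x$. In the mixed terms
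we may replace $\phi q_nS_n$ by its projection onto $L^2_-$, because $Z_n\in L^2_+$. Therefore,
for large $n$,
\[
 \eps_n(\phi)\leq c\Big\|\int_\RR\phi q_nS_nS_n^t\ud x\Big\|
 +c\|\Pi_-(\phi q_nS_n)\|_{L^2}^2+c\|\Pi_-(q_nS_n)\|_{L^2}^2 .
\]
We apply Lemma \ref{lem:sob} with $f=\chi_1\calR$, taking for $g_n$ the entries of
$\phi S_nS_n^t$, $\phi S_n$ and $\chi_1S_n$. It gives
$\sum\omega_n\tau_n^{2s}\eps_n(\phi)^2<\infty$, and the theorem follows.
\end{proof}

Theorem \ref{thm:B} is contained in the following statement.

\begin{corollary}\label{cor:three}
For $s\geq1/2$, conditions {\rm(i)} and {\rm(ii)} of Theorem \ref{thm:B} are equivalent to each
other and to the following one.
\begin{enumerate}
\item[\rm (iii)] On every compact interval $K\subset I$ there is a smooth diagonalization, with
respect to some weight $(\omega_n)$, whose error satisfies
$\sum\omega_n\tau_n^{2s}\gamma_n^2<\infty$.
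\end{enumerate}
\end{corollary}
\begin{proof}
Theorem \ref{thm:converse} gives (i)$\Rightarrow$(ii), Theorem \ref{thm:turan} gives
(ii)$\Rightarrow$(iii), and Theorem \ref{thm:direct}(b) gives (iii)$\Rightarrow$(i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
If $A$ is bounded, then $\omega_n\asymp1$, $\tau_n\asymp n$ and
$W_n\asymp\operatorname{diag}(1,a_{n-1}^2)$. Hence
\[
 \eps_n(\phi)\asymp|\beta_{n-1}(\phi)|+|\beta_n(\phi)|+|\alpha_n(\phi)|/a_{n-1}.
\]
So condition (ii) of Theorem \ref{thm:B} implies condition (ii) of Theorem \ref{thm:A}.
Conversely, if $\alpha_n(\phi)\to0$ for some $\phi$ with $\int\phi=1$, then
$a_{n-1}\sup|\tilde\phi|\geq\frac12-o(1)$. Thus $\inf a_n>0$, and the two conditions coincide.
\end{proof}

\section{Applications}\label{sec:appl}
We give two consequences of our results in which the defects no longer appear.

\subsection{Perturbations of an arbitrary background}
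The perturbation results quoted in the introduction rely on explicit knowledge of the unperturbed
operator. By Corollary \ref{cor:three}, regularity of its density on one interval is enough.

\begin{corollary}\label{cor:pert}
Let $s\geq1/2$, and suppose that $A$ satisfies condition {\rm(i)} of Theorem \ref{thm:B}. Let
$\check A$ be a Jacobi matrix with the coefficients $\check a_n>0$ and $\check b_n$, and let
$t_n=|\check a_n-a_n|+|\check b_n-b_n|$. Assume that
\begin{enumerate}[\rm (a)]
\item $A$ is bounded and $\sum n^{2s}t_n^2<\infty$, or
\item $\check a_n\equiv a_n$, $t_n\to0$ and $\sum\omega_n\tau_n^{2s}t_n^2<\infty$, where
$\omega_n$ and $\tau_n$ are computed for $A$.
\end{enumerate}
Then $\check A$ also satisfies condition {\rm(i)} of Theorem \ref{thm:B}.
\end{corollary}
\begin{proof}
The operator $\check A$ is a bounded perturbation of $A$, so it is self-adjoint. Let $(G_n)$ be the
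diagonalization for $A$ from Theorem \ref{thm:turan}, and let
$\check X_n=G_{n+1}^{-1}\check B_nG_n$. In case (a) we have $\inf a_n>0$ and $W_n\asymp\Id$. Hence
$G_n=O_K(1)$ and $\check B_n-B_n=O_K(t_n)$. In case (b), by \eqref{eq:B},
\[
 \check X_n=X_n\big(\Id+(\check b_n-b_n)E(G_n^te_1)(G_n^te_1)^t\big),
\]
and we use \eqref{eq:Ge}. In both cases $\check X_n=X_n+O_K(\omega_nt_n)$. So $(G_n)$ is a smooth
diagonalization for $\check A$ with the error $\gamma_n+t_n$, and Theorem \ref{thm:direct}(b)
applies.
\end{proof}

\subsection{Slowly oscillating coefficients}
In this subsection $|a_n-1|+|b_n|=O(n^{-\delta})$ for some $\delta>0$. We extend $A$ to
$\ell^2(\ZZ)$ by setting $a_{-1}=0$, $a_n=1$ for $n<-1$, and $b_n=0$ for $n<0$. This does not
change $[f]_{j,k}$ for $j,k\geq0$. All sequences below are bounded and indexed by $\ZZ$, and
decay estimates refer to $n\to+\infty$. A sequence is \emph{rapidly decreasing} if it decays faster
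than any power in all directions. By an \emph{$m$-linear expression} in sequences
$x^1,\dots,x^m$ we mean
\[
 n\longmapsto\sum_{k\in\ZZ^m}\ell(k)\,x^1_{n+k_1}\cdots x^m_{n+k_m},
\]
where $\ell$ is rapidly decreasing. We write $\hat\kappa(\xi)=\sum_n\kappa_ne^{-in\xi}$.

\begin{lemma}\label{lem:expand}
Let $\phi\in C_c^\infty((-2,2))$ and $M\geq0$. Up to an error $O(n^{-(M+1)\delta})$, each of the
sequences $(\beta_n(\phi))$ and $(\alpha_{n+1}(\phi))$ is a finite sum of $m$-linear expressions in
$a-1$ and $b$ with $1\leq m\leq M$. If $\phi$ is even, then their linear parts are $\kappa*b$ and
$2\kappa*(a-1)$, respectively, where
\[
 \hat\kappa(2\vartheta)=\frac{\pi\phi(2\cos\vartheta)}{2\sin\vartheta},\qquad0<\vartheta<\pi .
\]
\end{lemma}
\begin{proof}
If $T$ is a symmetric tridiagonal matrix with $\|T\|\leq R$, then the power series and unitarity
of $e^{itT}$ give
\begin{equation}\label{eq:speed}
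 |(e^{itT})_{j,k}|\leq c_{N,R}(1+|t|)^N(1+|j-k|)^{-N}\qquad\text{for every }N .
\end{equation}
Let $A_0$ be the free matrix on $\ell^2(\ZZ)$. On the spectra of $A$ and $A_0$, the function
$\tilde\phi$ coincides with the Fourier transform of a Schwartz function. We expand $e^{itA}$ in
powers of $A-A_0$ up to the order $M$ by iterating Duhamel's formula. By \eqref{eq:speed}, the
term of order $m$ gives $m$-linear expressions, and the remainder is $O(n^{-(M+1)\delta})$.

The terms of order zero and one can be read off from the resolvent, as in \eqref{eq:bv}. For
$x=2\cos\vartheta$,
\[
 (A_0-x-i0)^{-1}_{j,k}=\frac{ie^{-i\vartheta|j-k|}}{2\sin\vartheta}.
\]
The real part equals $0$ for $j=k$ and $1/2$ for $|j-k|=1$, so the terms of order zero vanish. Let
$\varrho(\vartheta)=\phi(2\cos\vartheta)/(2\sin\vartheta)$. By the resolvent identity, the linear
parts of $\beta_n(\phi)$ and $\alpha_{n+1}(\phi)$ are
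\begin{gather*}
 \sum_k\int_0^\pi\varrho(\vartheta)
 \Big(b_{n+k}\cos(2k\vartheta)+2(a_{n+k}-1)\cos((2k+1)\vartheta)\Big)\ud\vartheta,\\
 \sum_k\int_0^\pi\varrho(\vartheta)
 \Big(2(a_{n+k}-1)\cos(2k\vartheta)+b_{n+k}\cos((2k-1)\vartheta)\Big)\ud\vartheta .
\end{gather*}
If $\phi$ is even, then $\varrho(\pi-\vartheta)=\varrho(\vartheta)$, and the odd multiples of
$\vartheta$ do not contribute.
\end{proof}

We call $\kappa$ a \emph{high-pass kernel} if $\hat\kappa$ is smooth and vanishes near $2\pi\ZZ$.
Let $\scrS_\lambda$ be the class of sequences $x$ such that $(\kappa*x)_n=O(n^{-\lambda})$ for every
high-pass kernel, and let $\scrS_\infty=\bigcap_\lambda\scrS_\lambda$. Thus $(x_n:n\geq0)$ is slow if
and only if $x\in\scrS_\infty$. The definition and the next lemma also apply to sequences with values
in a Banach algebra.

\begin{lemma}\label{lem:slow}
Let $m\geq2$, and let $x^1,\dots,x^m\in\scrS_\lambda$ be $O(n^{-\delta})$. Then every $m$-linear
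expression in $x^1,\dots,x^m$ belongs to $\scrS_{\lambda+\delta}$.
\end{lemma}
\begin{proof}
Let $\kappa$ be a high-pass kernel. Take $\epsilon>0$ such that $\hat\kappa$ vanishes near
$[-m\epsilon,m\epsilon]$. Let $\hat\eta$ be smooth, supported in $[-\epsilon,\epsilon]+2\pi\ZZ$ and
equal to $1$ near $0$. Then $\eta*x^i=O(n^{-\delta})$ and $x^i-\eta*x^i=O(n^{-\lambda})$. Replacing
each $x^i$ by $\eta*x^i$ changes the expression by $O(n^{-\lambda-\delta})$. The Fourier series of the
new expression is supported in $[-m\epsilon,m\epsilon]+2\pi\ZZ$, so its convolution with $\kappa$ is
zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
Suppose that the density is smooth and positive. By Theorem \ref{thm:A}, the defects are
$O(n^{-N})$ for every $N$. Clearly $a-1,b\in\scrS_\delta$. Assume that $a-1,b\in\scrS_\lambda$. By
Lemma \ref{lem:expand} with large $M$ and Lemma \ref{lem:slow}, the linear parts $\kappa*b$ and
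$\kappa*(a-1)$ belong to $\scrS_{\lambda+\delta}$ for every even $\phi$. Given a high-pass kernel
$\kappa'$, we can choose $\phi$ so that $\hat\kappa=1$ on the support of $\widehat{\kappa'}$. Then
$\kappa'*\kappa=\kappa'$, which shows that $a-1,b\in\scrS_{\lambda+\delta}$. By induction, both
sequences are slow.

Conversely, suppose that $a-1,b\in\scrS_\infty$, and fix a compact interval $K\subset(-2,2)$. We use
a variant of the iterated diagonalization of \cite{Stolz}. For $m\geq1$, let $\calA_m$ be the class
of sequences of smooth complex functions on $K$ which are $O_K(n^{-m\delta})$ and belong to
$\scrS_\infty$ as $C^l(K)$-valued sequences for every $l$. This class is invariant under shifts,
complex conjugation, and convolution with rapidly decreasing kernels depending smoothly on $x$. By
Lemma \ref{lem:slow}, $\calA_m\calA_{m'}\subset\calA_{m+m'}$. Taylor's formula of arbitrarily high
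order then shows that $1/a_n-1$, extended by zero for $n<0$, is in $\calA_1$, and that
$\sqrt{1+|y|^2}-1\in\calA_{2m}$ for $y\in\calA_m$.

The limit of $B_n(x)$ is smoothly conjugate in $\SL(2,\RR)$ to the rotation by
$\vartheta=\arccos(x/2)$. For $n\leq0$ let $B_n$ be equal to this limit. Then for $m=1$ there are
$G_n=O_K(1)$ in $\SL(2,\RR)$ such that
\begin{equation}\label{eq:step}
 G_{n+1}^{-1}B_nG_n\zeta=\lambda_n\zeta+\nu_n\bar\zeta,\qquad
 (\lambda_n-e^{i\vartheta})\in\calA_1,\qquad(\nu_n)\in\calA_m .
\end{equation}
Assume \eqref{eq:step} for some $m$. Given $y\in\calA_m$, we multiply $G_n$ on the right by the
unimodular map $\zeta\mapsto\sqrt{1+|y_n|^2}\,\zeta+y_n\bar\zeta$. The condition on $\lambda_n$ is
preserved, and modulo $\calA_{m+1}$ the new coefficient of $\bar\zeta$ equals
\begin{equation}\label{eq:hom}
 \nu_n+e^{i\vartheta}y_n-e^{-i\vartheta}y_{n+1}.
\end{equation}
For $x\in K$ the angle $2\vartheta$ stays away from $2\pi\ZZ$. Take a smooth $2\pi$-periodic function
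$\hat\eta$ which equals $1$ near $0$ and vanishes near all these angles. Let
\[
 y=\kappa_x*\nu,\qquad
 \widehat{\kappa_x}(\xi)=\frac{\hat\eta(\xi)}{e^{i(\xi-\vartheta)}-e^{i\vartheta}} .
\]
Then \eqref{eq:hom} equals $(\nu-\eta*\nu)_n$, which is $O_K(n^{-N})$ for every $N$. So
\eqref{eq:step} holds with $m+1$.

Therefore, for every $m$ there is a smooth diagonalization on $K$ with the weight $\omega_n\equiv1$
and the error $n^{-m\delta}$. By Theorem \ref{thm:direct}(b), $\mu$ is absolutely continuous on
$(-2,2)$ and $\log\mu'\in H^s_\loc((-2,2))$ for every $s$. This completes the proof.
\end{proof}

\begin{remark}\label{rem:sharp}
The range $s\geq1/2$ in Theorems \ref{thm:A} and \ref{thm:B} cannot be enlarged. Let $b_n\equiv0$,
$a_{2k}=(k+1)/(k+2)$ and $a_{2k+1}=1$. By Lemma \ref{lem:expand} with $M=0$, the defects on $(-2,2)$
are $O(1/n)$, so condition (ii) holds for every $s<1/2$. On the other hand, $p_{2k+1}(0)=0$ and
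$|p_{2k}(0)|=1/(k+1)$. Hence $\mu$ has an atom at $0$.
\end{remark}

\end{document}
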